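# Deformation quantization of nonlinear scalar field theory, exact in the interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We quantize the Peierls bracket of a semilinear or quasilinear scalar field theory on any globally hyperbolic spacetime of dimension at least two. The algebras are formal series in ħ only. There is no expansion in a coupling constant and no cutoff on the interaction. The algebras are flat deformations of the classical algebras of functionals on the full solution spaces. They satisfy Einstein causality, inherit isotony and the time-slice property from the classical theory, and contain renormalized local fields obeying the field equation.

## 1. Introduction

Brunetti, Fredenhagen and Ribeiro [BFR] built algebras of functionals for nonlinear hyperbolic field theories, with the Peierls bracket as Poisson structure. Their motivation was that quantum field theory should be a deformation of this structure. Khavkine [Kh] likewise asks for a deformation that is coherent over spacetime regions. The classical structure is non-perturbative. The problem is to deform it in ħ alone, without losing locality.

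To my knowledge, the best previous results are these.

* **Perturbation theory.** Causal nets exist as formal series in the *interaction* [BF, DF, HW1], and they satisfy the time-slice axiom [CF]. They describe the formal neighbourhood of one classical solution.
* **Free fields.** Hawkins, Rejzner and Visser [HRV] showed that the microcausal functionals of [BFR] are not closed under the bracket. For linear field equations they gave a corrected class, with a star product and the time-slice property.
* **Regular interactions.** Hawkins and Rejzner [HR] obtained formulas that are non-perturbative in the coupling for regular interactions. These are nonlocal and need no renormalization.
* **The φ⁴ model.** Following a proposal of Hollands, Collini [Co] carried out Fedosov quantization over the solution space and constructed causally commuting fields. This is the closest result. Its setting has compact Cauchy surfaces and a compactly supported coupling; see also [TZ, §2].

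We treat arbitrary smooth potentials, and also quasilinear theories, whose light cones depend on the field. We assume neither spatial compactness, nor power-counting renormalizability, nor global existence of solutions. We obtain a deformation for every region, compatible with inclusions.

The proof has three steps.

1. We construct time-ordered products that depend smoothly and locally on the linearized operator. They satisfy the perturbative agreement condition of Hollands and Wald [HW2] for all its variations (Theorem 5.1). Earlier versions treat the metric in dimension greater than two [HW2] and the mass [Co, DHP].
2. We show that quantum evolution through a nonlinear region takes Taylor series of functionals to Taylor series of functionals (Theorem 7.2). This uses Hollands' flat connection, described in [Co, TZ].
3. We obtain charts by switching off the nonlinearity in a compact set, and glue them using step 2. The use of Møller maps as Darboux charts was proposed in [BFR, §5].

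We do not prove convergence in ħ. We also do not prove covariance under isometries, because our renormalization prescription uses auxiliary choices.

## 2. Setting and main theorem

### Geometry and Lagrangians

Let $(M,g)$ be globally hyperbolic, of dimension $d\ge2$ and signature $(-,+,\dots,+)$. Causal notions and integrals refer to $g$.

A *region* is an open causally convex set. A subregion $N\subset O$ is *Cauchy* if it meets every inextendible causal curve of $O$. A *switch* is a smooth function $\theta$ equal to $0$ in the past of one Cauchy surface and to $1$ in the future of a later one. It is a *switch in $N$* if both surfaces lie in $N$.

Fix one of the following two classes of real Lagrangians.

* **(S)** $L=-\frac12g^{-1}(d\varphi,d\varphi)-U(x,\varphi)$, with $U$ any smooth function. Put $\mathcal J=M\times\mathbb R$ and $g_-=g$.
* **(Q)** $L$ is smooth on an open subset of the jet bundle $\mathcal J=J^1(M,\mathbb R)$. At each point, $-\partial^2L/\partial(d\varphi)^2$ is the inverse of a Lorentz metric whose light cone lies strictly between those of a fixed narrower metric $g_-$ and of $g$.

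Let $C\subset T^*M$ be the closed convex cone of future $g_-$-causal covectors, including $0$. All characteristic covectors lie in $C\cup-C$.

Condition (Q) says that the inverse metric is negative on nonzero $g$-causal covectors and positive on nonzero covectors that are not $g_-$-timelike. So both classes are convex. Call a Lagrangian *quadratic* if it is polynomial of degree at most two. If $L_2$ is the second Taylor polynomial of $L$ at a solution $\varphi_1$, and $0\le\chi\le1$ is smooth, then
$$L_\chi=L_2+\chi(L-L_2)\tag{2.1}$$
is in the same class and still has $\varphi_1$ as a solution.

Write $E$ for the Euler–Lagrange operator and $P$ for its linearization. Give the set $\mathrm{Sol}(O)$ of smooth solutions on $O$ the topology of $C^\infty(O)$. We use the following standard facts.

* $P$ is onto $C^\infty(O)$ and has Green operators $\Delta^R$ and $\Delta^A=(\Delta^R)^t$ [BGP]. Put $\Delta=\Delta^R-\Delta^A$. For a switch $\theta$, the operator $\Pi=\Delta[P,\theta]$ projects onto $\ker P$.
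* Solutions of $E(\varphi)=j$ are determined by their Cauchy data, with propagation speed bounded by $g$. Data and sources close to those of a given solution yield a solution on any prescribed relatively compact set. It depends continuously on them, and smoothly on parameters [H2, Ch. VI; Ri]. We call this *Cauchy stability*.

### Classical observables

Let $Z$ be an open set of parameters in some $\mathbb R^m$. Write covectors on $Z\times O^n$ as $(\zeta;\xi_1,\dots,\xi_n)$. A distribution on $Z\times O^n$ is a *microcausal family* if its wave front set has no covector with all $\xi_i\in C$, and none with all $\xi_i\in-C$. Since $0\in C$, such a family depends smoothly on $z\in Z$.

A smooth functional $F$ on a convex open subset of $C^\infty(O)$ is *admissible* if:

* all kernels $F^{(n)}[f]$ are supported in $K^n$, for one compact $K\subset O$;
* $F^{(n)}[f_z]$ is a microcausal family for every smooth family $f_z$.

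This adds to the definition in [BFR] a uniformity in the field, the need for which was shown in [HRV]. Local functionals $\int\lambda(j^k\varphi)$ of compact spacetime support are admissible. So are polynomials with microcausal kernels, and smooth functions of finitely many admissible functionals. Near a given configuration, a functional supported in a subregion $N$ can equally be regarded as a functional on $C^\infty(N)$.

If solutions blow up, $\mathrm{Sol}(O)$ need not be a manifold. We therefore retain Taylor expansions. An *arc* based at $\varphi\in\mathrm{Sol}(O)$ is a formal solution $\varphi+\varepsilon u_1+\varepsilon^2u_2+\cdots$. Let $\mathscr P_O$ be the sheaf on $\mathrm{Sol}(O)$ of $\mathbb C[[\varepsilon]]$-valued functions of arcs that are given, locally in the base point, by admissible functionals. Let $\mathcal P(O)$ be its algebra of global sections. We will see that the Peierls bracket
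$$\{F,G\}=\langle F',\Delta G'\rangle$$
makes $\mathcal P(O)$ a Poisson algebra.

**Main Theorem.** *Let $L$ be of class (S) or (Q). There is a functor $O\mapsto\mathcal A(O)$ from regions and inclusions to unital associative $*$-algebras over $\mathbb C[[\hbar]]$, with natural $*$-homomorphisms $\sigma:\mathcal A(O)\to\mathcal P(O)$, such that the following hold.*

1. **Deformation.** *$\mathcal A(O)\cong\mathcal P(O)[[\hbar]]$ as a module, with $\sigma$ the constant term, and*
$$\sigma\big([a,c]/i\hbar\big)=\{\sigma a,\sigma c\}.$$
2. **Causality.** *If $O_1,O_2\subset O$ are spacelike separated, the images of $\mathcal A(O_1)$ and $\mathcal A(O_2)$ commute.*
3. **Isotony and time slice.** *The map $\mathcal A(O_1)\to\mathcal A(O_2)$ is injective, or surjective, whenever $\mathcal P(O_1)\to\mathcal P(O_2)$ is. It is an isomorphism if $O_1$ is Cauchy in $O_2$ and every solution on $O_1$ extends to $O_2$.*
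4. **Fields.** *Every smooth function $\lambda$ on $\mathcal J$ (on the domain of $L$ in case (Q)) with compact spacetime support in $O$ defines $\widehat\lambda\in\mathcal A(O)$, with $\sigma\widehat\lambda=\int\lambda$. About each solution, $\widehat\lambda$ is given by the renormalized Bogoliubov series. The quantized field equation $\widehat{\langle E,f\rangle}=0$ holds for all test functions $f$.*

**Corollary.** *Suppose that all smooth data on every spacelike Cauchy surface of $M$ have global solutions. Then $\mathcal P(O)$ is an algebra of ordinary functions on $\mathrm{Sol}(O)$, and $\mathcal A$ is a net satisfying isotony, Einstein causality and the time-slice axiom.*

Examples are the sine-Gordon model in any dimension and the defocusing φ⁴ model for $d\le4$, with constant coupling of any size.

## 3. Wave front calculus with parameters

We use Hörmander's rules for products, pullbacks and integrals [H1, §8.2]. Microcausal families are stable under differentiation, multiplication by smooth functions, smooth changes of parameter, and integration over compactly supported variables.

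Call a family $k(x;y_1,\dots,y_n)$ *causal* if every $(\zeta;\xi,\eta_1,\dots,\eta_n)\in WF(k)$ satisfies, for either sign,
$$\eta_1,\dots,\eta_n\in\pm C\quad\Longrightarrow\quad-\xi\in\pm C\setminus0 .$$
Multidifferential operators with smooth coefficients are causal, since $C$ is convex and $C\cap-C=0$. Put
$$\Gamma=\{(\zeta;\xi,\eta):\ \xi\in C\setminus0,\ \eta\in-C\setminus0\}.$$

**Lemma 3.1.** *Assume that all integrations are proper.*

*(a) Substituting a causal kernel into a causal kernel, or into a microcausal family, gives a kernel of the same type.*

*(b) Let $u(x_I)$ and $v(x_{I^c})$ be microcausal. Multiply $uv$ by finitely many factors $\omega(x_i,x_j)$, with $i\in I$, $j\notin I$ and wave front sets in $\Gamma$. The product exists and is microcausal.*

*Proof.* Choose for each factor a covector that is zero or in its wave front set. We show that a forbidden sum forces all of them to vanish. This proves both existence and the wave front bound. By symmetry, consider the sign $+$.

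(a) Suppose the free input covectors lie in $C$. The inner kernel passes a covector in $C$ to the outer one, and that covector is zero only if the whole inner covector is zero. Now apply the hypothesis on the outer kernel.

(b) Suppose all total covectors lie in $C$. The factors $\omega$ contribute elements of $-C$ at $x_{I^c}$. So the covectors of $v$ lie in $C$, and therefore vanish. The contributions of the factors $\omega$ then vanish, and finally so does that of $u$. For the sign $-$, start with $u$. ∎

A *background* $b$ on $O$ is a homogeneous quadratic Lagrangian in our class.

**Lemma 3.2.** *For a smooth family of backgrounds, $\Delta^R$ and $\Delta^A$ are causal, and $WF(\Delta)\subset\Gamma\cup-\Gamma$.*

*Proof.* Near the diagonal, use the Hadamard–Riesz expansion [BGP, Ch. 2]. Each term is a smooth function of $(z,x,y)$ times a fixed Riesz distribution, evaluated on the normal coordinates of $x$ about $y$. Over $x=y$ its singular covectors have the form $(0;\xi,-\xi)$. Elsewhere they are conormal to the light cone, so $\xi$ and $-\eta$ are nonzero, null and equally oriented. These covectors form one closed cone, the same for all terms.

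The remainder after $N$ terms is obtained by applying $\Delta^R_z$ to a kernel whose joint differentiability tends to infinity with $N$. Differentiating the equation in $z$ and using energy estimates gives the same property for the remainder. So $\Delta^R$ is causal near the diagonal, and is smooth there off the light cone.

Let $G$ be $\Delta^R$ cut off near the diagonal, and write $PG=1-R$. Then $R$ is causal. On compact sets it advances a time function by a fixed positive amount. Hence $\Delta^R=\sum_kGR^k$ is a locally finite sum, and Lemma 3.1 applies. The proof for $\Delta^A$ is the same. Finally, $\Delta$ is a bisolution, so its singular covectors are characteristic. ∎

### Wick algebras

A *two-point kernel* is a family $\omega$ with
$$\omega-\omega^t=i\Delta,\qquad\bar\omega=\omega^t,\qquad WF(\omega)\subset\Gamma .$$
To construct one, split $i\Delta=u_++u_-$ microlocally along $\Gamma$ and $-\Gamma$. Modulo smooth functions, $u_+^t$ and $\bar u_+$ both equal $-u_-$. So $\frac12\mathrm{Re}(u_++u_+^t)+\frac i2\Delta$ is a two-point kernel.

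The difference $w$ of two such kernels is symmetric. Hence $WF(w)\subset\Gamma\cap-\Gamma$, and $w$ is smooth. For a fixed background, $\Pi\omega\Pi^t$ is a two-point kernel that is also a bisolution.

Let $W_b(O)$ consist of the polynomials in a field $\psi$, over $\mathbb C[\hbar,\hbar^{-1}]$, with compactly supported microcausal kernels. The product is
$$a\star c=\sum_k\frac{\hbar^k}{k!}\langle a^{(k)},\omega^{\otimes k}c^{(k)}\rangle ,\tag{3.1}$$
and the involution is complex conjugation. We identify the descriptions by $\omega$ and $\omega+w$ through $\exp(\frac\hbar2\langle w,\delta^2/\delta\psi^2\rangle)$. The algebra is graded by $\deg\psi=1$ and $\deg\hbar=2$. The derivative $\delta_u$ in a smooth direction $u$ is a derivation. For a subregion $N$, the subalgebra $W_b(N)$ depends only on $b|_N$.

By Lemma 3.1, formula (3.1) and the changes of $\omega$ preserve microcausal families. They therefore also act on ħ-series of admissible functionals, and they commute with taking Taylor series.

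### Changing the background

Let two quadratic Lagrangians differ on a compact set. The retarded Møller map $r$ is defined by
$$E_1(r\psi)=E_0(\psi),\qquad r\psi-\psi\ \text{ has past-compact support}.$$
Its linear part $r_0=1-\Delta_1^R(P_1-P_0)$ and the transpose of $r_0$ are causal. The identity $r_0\Delta_0^R=\Delta_1^R$ gives $r_0\Delta_0r_0^t=\Delta_1$. So $r_0\omega r_0^t$ is a two-point kernel for $P_1$. Using it in the source algebra, $r^*a=a\circ r$ is an isomorphism $W_{b_1}\to W_{b_0}$. These maps compose transitively.

A *vertex* is a function on $\mathcal J$ that is polynomial in the fibre and has compact spacetime support. We use the same letter for its integral, a functional of $\psi$.

Let $b\mapsto a_b\in W_b(O)$ give a microcausal family on every smooth family of backgrounds. Let $G$ be a real vertex of degree at most two, with quadratic part $G_2$. Define
$$\nabla_Ga=\partial_\varepsilon\big|_0\ r_\varepsilon^*\,a_{b+\varepsilon G_2},$$
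where $r_\varepsilon$ is the Møller map from $b$ to $b+\varepsilon G$. Extend complex linearly in $G$. In terms of any family of two-point kernels,
$$\nabla_Ga=\partial_\varepsilon a-\langle a',\Delta^RG'\rangle+\tfrac\hbar2\langle w_G,a''\rangle,\qquad w_G=-\Delta^RG''\omega-\omega G''\Delta^A-\partial_\varepsilon\omega .\tag{3.2}$$
The kernel $w_G$ is smooth, being the derivative of a difference of two-point kernels. The $\nabla_G$ are derivations, and they commute by transitivity. Also,
$$[\delta_u,\nabla_G]=\nabla_{\delta_uG}.\tag{3.3}$$

Advanced Møller maps define $\nabla^A_G$ in the same way. Then
$$\nabla_G^Aa=\nabla_Ga+\tfrac i\hbar[G,a].\tag{3.4}$$
Indeed, the middle terms of (3.2) differ by $\langle a',\Delta G'\rangle$. The kernels $w_G$ differ by
$$\Delta G''\omega-\omega G''\Delta=i(\omega^tG''\omega-\omega G''\omega^t).$$
These give exactly the two terms of $\frac i\hbar[G,a]$ in (3.1).

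## 4. Extension to the diagonal

This section adapts the scaling methods of [BF, HW1, Da] to families. "Diagonal" means $x_1=\dots=x_n$.

Call a microcausal family $u$ *scalable* if, in every coordinate chart and near every point $(z,x,s=0,y)$, there is a finite expansion
$$u(z;x+sy_1,\dots,x+sy_n)=\sum_{j\in\mathbb Z,\ l\ge0}s^j(\log s)^l\,u_{jl}(z,x,s;y),\qquad s>0.\tag{4.1}$$
Here the $u_{jl}$ are microcausal families for the cones $C_{x+sy_i}$. Their parameters are $(z,x,s)$, with $s$ in a full neighbourhood of $0$. By rescaling $s$, it suffices to check (4.1) near $y=0$. For $u$ defined only off the diagonal, we require (4.1) at all non-diagonal $y$.

Call $u$ *conormal* if its singular covectors over the diagonal satisfy $\zeta=0$ and $\sum\xi_i=0$. For $n=1$ this means smooth. A conormal family is microcausal near the diagonal.

**Lemma 4.1.** *(a) Scalable families are conormal.*

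*(b) Every scalable family $u$ off the diagonal has a scalable extension $\operatorname{ext}u$. The map $\operatorname{ext}$ is linear over smooth functions. It commutes with permutations, restriction to subregions and changes of parameter.*

*Proof.* Use coordinates $w=(z,x_1)$ and $h=(x_i-x_1)_{i\ge2}\in\mathbb R^m$, with dual variables $\mu$ and $\nu$. In (4.1) put $s=r$, $x=x_1-ra$ and $y=(a,a+y_2,\dots,a+y_n)$. Average over $a$ against a bump function. This gives
$$u(w,ry)=\sum r^j(\log r)^l\,v_{jl}(w,r;y).\tag{4.2}$$
At $r=0$, integration over $a$ forces the $n$ covectors dual to the original $y_i$ to sum to zero. If the last $n-1$ vanish, then all do, which microcausality excludes. So for small $r$:

$(*)$ every covector in $WF(v_{jl})$ has a nonzero $y$-component.

(a) Fix a small $r$ in (4.2). By $(*)$ and compactness, singular covectors of $u$ over $h=0$ satisfy $|\mu|\le cr|\nu|$, with $c$ independent of $r$. Let $r\to0$.

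(b) Fix an embedding $\iota$ of $M$ in Euclidean space, and put $\varrho^2=\sum_{i<j}|\iota x_i-\iota x_j|^2$. Fix $\beta\in C_c^\infty(1,2)$ with $\int\beta(r)\,dr/r=1$. Define
$$\operatorname{ext}u=\mathrm{f.p.}\int_0^\infty\beta(\varrho/r)\,u\,\frac{dr}r .$$
The finite part is the constant term in the expansion of $\int_\epsilon^\infty$ in powers of $\epsilon$ and $\log\epsilon$.

By (4.2), near the diagonal this is a finite sum of terms
$$I(w,h)=\mathrm{f.p.}\int_0^\delta r^j(\log r)^l\,v(w,r;h/r)\,\frac{dr}r ,\tag{4.3}$$
where $v$ satisfies $(*)$ and is supported in a compact annulus in $y$. For a test function $f$, the pairing $\langle v(w,r;y),f(w,ry)\rangle$ is smooth in $r$. If we integrate only over $y$, it is smooth in $(w,r)$. So the finite part exists, and the stated algebraic properties follow from its definition.

*$I$ is conormal.* Fix $\gamma>0$ and consider the cone $|\mu|\ge\gamma|\nu|$. The part of (4.3) with $r>\delta'$ vanishes near $h=0$. After a cutoff in $w$, the remaining part has Fourier transform
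$$\mathrm{f.p.}\int_0^{\delta'}r^{j+m}(\log r)^l\,\hat v(\mu,r;r\nu)\,\frac{dr}r .$$
By $(*)$, there is $c>0$ such that $\hat v(\mu,r;\eta)$ and all its derivatives decrease rapidly for $|\eta|\le c|\mu|$. The finite part is bounded by finitely many $r$-derivatives of $\hat v(\mu,r;r\nu)$. Taking $\delta'\le c\gamma$ gives rapid decrease in the cone.

*$I$ is scalable.* Put $x_1=x+sy_1$ and $h=sy'$, with $y'$ small. The integrand vanishes for $r>s$. Substituting $r=sr'$ gives
$$s^j\int_{\epsilon/s}^1r'^{\,j}(\log s+\log r')^l\,v(z,x+sy_1,sr';y'/r')\,\frac{dr'}{r'} .$$
Its constant term in $\epsilon$ is $s^j$ times a polynomial in $\log s$. The coefficients are of two kinds.

* Integrals of the form (4.3), with $w$ replaced by $(z,x,s,y_1)$. Property $(*)$ survives this change of parameters.
* Coefficients of the logarithmic divergences. These are derivatives of $\delta(y')$ multiplied by moments of $r'$-derivatives of $v$ at $r'=0$. The moments are smooth by $(*)$.

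Both kinds are conormal, hence microcausal near $y=0$. ∎

**Lemma 4.2.** *A two-point kernel is scalable, and the coefficients in (4.1) can be chosen with wave front sets in $\Gamma$.*

*Proof.* In a chart, choose a constant $g_-$-timelike vector $e$. Then $\xi(e)$ has one strict sign on $C\setminus0$. Let $k(\tau)$, a multiple of $(\tau\pm i0)^{-1}$, be the convolution kernel that selects frequencies of that sign. Let $\kappa$ be an even cutoff with small support, equal to $1$ near $0$. By Lemma 3.2, modulo a smooth family,
$$\omega(x,x')=i\int\kappa(\tau)k(\tau)\,\Delta(x+\tau e,x')\,d\tau .$$

The rescaled operators $s^2P_z(x+sy,s^{-1}\partial_y)$ form a smooth family through $s=0$. The local part of Lemma 3.2 applies to their commutator functions $\Delta_s$ on any fixed ball, for small $s$. Moreover,
$$\Delta(x+sy,x+sy')=s^{2-d}\Delta_s(y,y').$$
We must therefore expand
$$\int\kappa(s\tau)k(\tau)\,\Delta_s(y+\tau e,y')\,d\tau$$
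for small $y,y'$. Split the integral by a fixed cutoff in $\tau$. The part near $\tau=0$ is a family through $s=0$ with wave front set in $\Gamma$.

In the other part put $p=s|\tau|$ and $q=1/|\tau|$. Then
$$\Delta_s(y+\tau e,y')=q^{d-2}\Delta_p(qy\pm e,qy').$$
This is smooth in all variables, because the two arguments are timelike separated. So this part equals $\int_0^\infty a(p,s/p)\,dp/p$, with $a\in C_c^\infty([0,\infty)^2)$ depending smoothly on $(z,x,y,y')$. By the singular asymptotics lemma [GG], such an integral equals $A(s)+B(s)\log s$, with $A$ and $B$ smooth up to $s=0$ and in the parameters. ∎

Consequently, the products in Lemma 3.1(b) are scalable when $u$ and $v$ are scalable and the other factors are derivatives of two-point kernels.

### Normalized kernels

In a chart, choose a bump function $\rho$ with $\int\rho=1$. Let $c_\alpha(x)$ be the constant term, as $s\to0$, of
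$$\iint(\partial_2^\alpha\omega)(x+sy,x+sy')\,\rho(y)\rho(y')\,dy\,dy' .$$
By Lemma 4.2 it is smooth in $x$ and in the parameters. Form the series $\sum c_\alpha(x)(x'-x)^\alpha/\alpha!$. Glue these series with a fixed partition of unity on $M$, and take the real symmetric part.

The result is a jet $\operatorname{reg}\omega$ along the diagonal. It depends locally and real-linearly on $\omega$. For a smooth real symmetric function it is the ordinary jet. By Borel's lemma we can subtract such a function and arrange $\operatorname{reg}\omega=0$. We then call $\omega$ *normalized*. Two normalized kernels differ by a function vanishing to infinite order on the diagonal.

## 5. Background-independent renormalization

For a vertex $F$, let $F^\psi=F(\psi+\cdot)$.

**Theorem 5.1.** *For all regions $O$ and backgrounds $b$ on $O$, there are symmetric, multilinear, degree-preserving maps $T_n$ from vertices to $W_b(O)$. They satisfy $T_0=1$, $T_1(F)=F+O(\hbar)$, and the following.*

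* **(T1)** *For normalized $\omega$, we have $T_n(F_1,\dots,F_n)(\psi)=t_n(F_1^\psi,\dots,F_n^\psi)$. In each multidegree, $t_n$ is a distribution on $O^n$ that is scalable on every smooth family of backgrounds.*
* **(T2)** *$T_n$ is compatible with restriction to subregions.*
* **(T3)** *$T(F_I,F_{I^c})=T(F_I)\star T(F_{I^c})$ if $\operatorname{supp}F_I$ does not meet $J^-(\operatorname{supp}F_{I^c})$.*
* **(T4)** *If $\deg G\le2$, then $T_n(G,F_2,\dots,F_n)=D_GT_{n-1}(F_2,\dots,F_n)$, where*
$$D_Ga=T_1(G)\star a-i\hbar\nabla_Ga .$$
* **(T5)** *$S(v)=\sum_n(i/\hbar)^nT_n(v,\dots,v)/n!$ is unitary for real $v$.*

Property (T1) and Lemma 3.1 imply that $T_n$ yields microcausal families in $W_b(O)$.

*Proof.* Provisionally put $T_1(F)=F$, using any normalized kernel. Step 3 corrects this choice. Suppose $n\ge2$ and that $T_m$ has been constructed for $m<n$.

**Step 1: a first extension.** The open sets
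$$U_I=\{x_i\notin J^-(x_j)\ \text{ for all }i\in I,\ j\notin I\},\qquad\emptyset\ne I\subsetneq\{1,\dots,n\},$$
cover the complement of the diagonal. The products $T(F_I)\star T(F_{I^c})$ agree on overlaps, by (T3) in lower orders and spacelike commutativity. This is the usual Epstein–Glaser step [BF]. By Wick's theorem, they define distributions $t_n^0$ off the diagonal. On $U_I$, these are sums of products as in Lemma 3.1(b).

Given non-diagonal $y$, choose a timelike covector that does not take the same value on all $y_i$. Splitting the indices by its values gives one $I$ such that $x+sy\in U_I$ for all small $s>0$, locally uniformly in $x$ and $y$. Hence $t_n^0$ is scalable. Put $\tilde t_n=\operatorname{ext}t_n^0$.

A change of normalized kernel adds to each component of $t_n^0$ smooth multiples of components of lower multidegree. The multipliers vanish to infinite order on the diagonal. Since $\operatorname{ext}$ is linear over smooth functions, $\tilde t_n$ transforms by the same rule.

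**Step 2: the failure of (T4) is local.** For $\deg G\le2$, put
$$e_n(G;F_2,\dots,F_n)=\big(D_GT_{n-1}(F_2,\dots,F_n)\big)(0)-\tilde t_n(G,F_2,\dots,F_n).$$
We claim that $e_n$ is the integral of a multidifferential expression, with coefficients smooth on $Z\times O$.

The expression is linear in $G$ and smooth along smooth curves of vertices $G$. It is therefore continuous in $G$ [KM, 2.11], and has a distribution kernel on $Z\times O^n$.

This kernel is supported on the diagonal. Indeed, by (3.4),
$$D_G(a\star c)=(D_Ga)\star c-i\hbar\,a\star\nabla_Gc=a\star D_Gc-i\hbar(\nabla_G^Aa)\star c .$$
Take $a$ and $c$ to be the later and earlier factors of $T_{n-1}$ in a causal splitting of all $n$ arguments. If $G$ belongs to the later group, $c$ is supported in $O\setminus J^+(\operatorname{supp}G)$. There the background is unchanged and the Møller map is the identity, so $\nabla_Gc=0$ by (T2). If $G$ belongs to the earlier group, then $\nabla^A_Ga=0$. In both cases (T4) in lower orders gives the product defining $t_n^0$.

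Next fix $G$. We check that both terms of $e_n$ are conormal in the remaining $n-1$ variables.

* For the first term, use (3.1) and (3.2) at $\psi=0$. The kernels $w_G$, $\Delta^RG'(0)$, $\omega^tG'(0)$ and $\omega^tG''\omega$ are smooth. For the last one, note that two covectors in $C$ cannot cancel. So the first term consists of a parameter derivative of $t_{n-1}$ and smooth multiples of components of $t_{n-1}$. Lemma 4.1(a) applies.
* For the second term, only covectors with $\xi_1=0$ contribute. On the full diagonal, use Lemma 4.1(a). Where $x_1\ne x_2=\dots=x_n$, factor off the first argument. The condition $\xi_1=0$ forces the covectors of all factors $\omega$ to vanish, leaving one from $WF(t_{n-1})$.

Locally, a distribution supported on the diagonal is a finite sum
$$\sum_\alpha\int c_\alpha\;\partial^{\alpha_1}G\cdot F_2\cdot\partial^{\alpha_3}F_3\cdots\partial^{\alpha_n}F_n ,$$
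where vertices stand for their coefficient functions and the $c_\alpha$ are distributions on $Z\times O$. Conormality says that $\sum_{\alpha_1}c_\alpha\partial^{\alpha_1}G$ is smooth for every $G$. Taking $G$ locally equal to coordinate monomials of increasing degree shows that each $c_\alpha$ is smooth. This proves the claim.

In particular $e_n$ is scalable. It is compatible with restriction to subregions. By the transformation rule in Step 1, it does not depend on the normalized kernel.

**Step 3: making the $D_G$ commute.** Since the $\nabla_G$ are commuting derivations, $[D_G,D_H]$ is left multiplication by $D_GT_1(H)-D_HT_1(G)$. The term of order $\hbar^0$ cancels. The term of order $\hbar$ is
$$i\hbar\big(\langle G',\Delta H'\rangle+\langle H',\Delta^RG'\rangle-\langle G',\Delta^RH'\rangle\big)=0 .$$
What remains is a constant $-i\hbar^2\Omega_b(G,H)$. Here $\Omega$ is real and depends only on the quadratic parts of $G$ and $H$.

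This constant equals $e_2(G;H)-e_2(H;G)$. So $\Omega$ is a bidifferential expression, smooth in families and local in $b$. The Jacobi identity for the $D_G$ says that $\Omega$ is a closed two-form on the convex set of backgrounds.

Fix a background $b_0$ on $M$ and put
$$\alpha_b(H)=\int_0^1s\;\Omega_{b_0+s(b-b_0)}(b-b_0,H)\,ds .$$
By locality, we may cut off $b-b_0$ outside a region containing the supports involved. The ordinary Poincaré lemma then gives $d\alpha=\Omega$. After integration by parts, $\alpha_b(H)$ is the pairing of $H_2$ with a section that is smooth in families and local in $b$.

Replace $T_1$ by
$$T_1(F)(\psi)=F(\psi)-\hbar\,\alpha_b(F^\psi).$$
This satisfies all the requirements for $n=1$. It changes $[D_G,D_H]$ by $i\hbar^2d\alpha(G,H)$, so now $[D_G,D_H]=0$. Restart the induction with this $T_1$.

**Step 4: definition of $T_n$.** In multidegrees where every argument has degree at least three, put $t_n=\tilde t_n$. Otherwise, move an argument $G$ of degree at most two to the first place and put $t_n=\tilde t_n+e_n$.

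If there are two such arguments $G$ and $H$, the two definitions are the values at $0$ of $D_GD_HT_{n-2}$ and $D_HD_GT_{n-2}$. They agree by Step 3. Define $T_n$ by the formula in (T1). Steps 1 and 2 give (T1)–(T3) and independence of the normalized kernel.

By (3.3), $[\delta_u,D_G]=D_{\delta_uG}$. So $\delta_u$ acts on both sides of (T4) by differentiating the arguments. The two sides are polynomials in $\psi$ that agree at $0$ for all arguments. Hence they agree.

**Step 5: unitarity.** For real $v$ put $S^\dagger(v)=(S(v)^*)^{-1}$, up to order $n$. Its coefficients $T_m^\dagger$ equal $T_m$ for $m<n$. The coefficient $T_n^\dagger$ is $\pm T_n^*$ plus products of lower ones, so it satisfies (T1) and (T2). It satisfies (T3) because both $*$ and inversion reverse products.

In generating form, (T4) reads
$$\nabla_GS(v)=S'(v)G-\tfrac i\hbar T_1(G)\star S(v),\tag{5.1}$$
where $S'(v)G=\partial_\tau S(v+\tau G)|_{\tau=0}$. Taking adjoints and differentiating the inverse gives the same identity for $S^\dagger$. Finally, $T_n\mapsto T_n^\dagger$ is a real-affine involution. So $\frac12(T_n+T_n^\dagger)$ satisfies all five properties. ∎

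## 6. The perturbative algebra about one solution

We recall the constructions of [BF, CF] in the form we need.

Complete $W_b(O)$ by allowing series whose degrees are bounded below and whose terms have a common compact support. Using a bisolution $\omega$, divide by the series that vanish on $\ker P$. Call the quotient $\widehat W_b(O)$.

The map $a\mapsto a\circ\Pi$ is a homomorphism whose kernel is this ideal. It commutes with changes of bisolution, so the ideal is independent of that choice. Møller isomorphisms descend to the quotients.

For $N\subset O$, the map $\widehat W(N)\to\widehat W(O)$ is injective. This is because a linear solution on $N$ agrees, on any given compact set, with one on $O$. If $N$ is Cauchy, the map is bijective. Its inverse is $a\mapsto a\circ\Pi$, for a switch in $N$.

A sequence in $\widehat W$ *converges* if it has representatives such that:

* the supports lie in one compact set, and the degrees have a common lower bound;
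* in each degree the polynomial order is bounded, and each kernel converges in a Hörmander space $\mathcal D'_\Lambda$, with $\Lambda$ a closed cone disjoint from $\pm C^n$.

Limits are unique. Multiplication by a fixed element and all the maps above are sequentially continuous. The smallest sequentially closed unital subalgebra containing the linear fields is the whole algebra [H1, §8.2; CF, §2].

An *interaction* $v$ is a real formal series of vertices of degree at least three, with a common compact support. Then $S(v)$ is $1$ plus terms of positive degree. Property (T3) gives
$$S(u+v+w)=S(u+v)S(v)^{-1}S(v+w)\quad\text{if }\operatorname{supp}u\cap J^-(\operatorname{supp}w)=\emptyset .\tag{6.1}$$

Put $S_v(w)=S(v)^{-1}S(v+w)$. For a relatively compact region $N$, let $B_v(N)\subset\widehat W(O)$ be the sequentially closed algebra generated by the coefficients in $\tau$ of $S_v(\tau F)$, for vertices $F$ supported in $N$. It is a $*$-algebra by (T5). By (6.1), $S_v(w)$ depends on $v$ only near $J^-(\operatorname{supp}w)$. So these definitions extend to $v$ with past-compact support.

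Suppose $v=v'$ near $K=J^+(\bar N)\cap J^-(\bar N)$, both compactly supported. Write $v'-v=u_++u_-$ with $\operatorname{supp}u_\pm\cap J^\mp(K)=\emptyset$. Then (6.1) gives
$$S_{v'}(w)=S_v(u_-)^{-1}S_v(w)S_v(u_-),\qquad\operatorname{supp}w\subset N .$$
This identifies $B_v(N)$ with $B_{v'}(N)$. The identification is canonical, since it is continuous and matches the generators.

For a solution $\varphi$ of $L$, let $b_\varphi$ be the degree-two part of the Taylor series of $L(\varphi+\psi)$. Let $\ell_\varphi$ be the sum of the higher terms. Define
$$\mathcal B(O,L,\varphi)=\varinjlim_{N\Subset O}B_{\chi\ell_\varphi}(N),$$
using the background $b_\varphi$ and cutoffs $\chi\in C_c^\infty(O)$ equal to $1$ near $K$.

**Proposition 6.1.**

*(a) Inclusions of regions induce injective $*$-homomorphisms, functorially. Spacelike separated regions have commuting images.*

*(b) If $L$ is quadratic on $O$, then $\mathcal B(O)=\widehat W(O)$.*

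*(c) Cauchy inclusions induce isomorphisms.*

*Proof.* Part (a) follows from (T2) and (6.1). Part (b) follows because linear fields generate $\widehat W$.

For (c) we follow [CF]. Let $O_1\subset O$ be Cauchy, with a Cauchy temporal function $t$ on $O_1$, and let $N\Subset O$. Take $v=\theta\ell_\varphi$, with $\theta$ of past-compact support and equal to $1$ near the causal futures of $\bar N$ and of $\{t=-3\}$. Take $\rho(t)$ supported in $|t|<2$ and equal to $1$ for $|t|\le1$. Split $(1-\rho)v=v_-+v_+$ into its earlier and later parts.

Let $w$ be supported in a relatively compact subregion of $\{|t|<1\}$. If the cutoff $\chi$ equals $1$ on a large enough compact set, (6.1) gives
$$S(\chi v_-)^{-1}S(w)S(\chi v_-)=S_v(-\chi\rho v)^{-1}S_v(w-\chi\rho v),$$
and both sides are independent of $\chi$. The free algebras of these subregions exhaust $\widehat W(O)$. So conjugation by $S(\chi v_-)^{-1}$ stabilizes on each element as $\chi$ grows. It defines an endomorphism $\gamma$ of $\widehat W(O)$ with range in $\bigcup B_v(N_1)$, the union over $N_1\Subset\{|t|<2\}$.

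The opposite conjugation also stabilizes. To see this, take $w$ in a Cauchy subregion preceding $\operatorname{supp}v_-$. Then
$$S(\chi v_-)S(w)S(\chi v_-)^{-1}=S(\chi v_-+w)S(\chi v_-)^{-1}$$
depends on $\chi$ only near the compact set $J^+(\operatorname{supp}w)\cap\operatorname{supp}v_-$. Hence $\gamma$ is onto.

So each element of $B_v(N)$ lies in some $B_v(N_1)$. Closures in $\widehat W(O_1)$ and $\widehat W(O)$ agree, because the isomorphism between them is continuous in both directions. ∎

## 7. Exact Cauchy evolution

### The classical statement

**Proposition 7.1.** *Let $R\subset O$ be Cauchy, and let $F$ be admissible near a solution $\varphi_1$. There is an admissible $G$, supported in $R$, that equals $F$ on all arcs based near $\varphi_1$.*

*Proof.* Choose a region $N\Subset O$ containing $\operatorname{supp}F$, and a switch $\theta$ in $R$. Let $E_\chi$ be the Euler–Lagrange operator of (2.1). Here $\chi$ has compact support and equals $1$ near
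$$\big(J^-(\bar N)\cap\operatorname{supp}\theta\big)\cup\big(J^+(\bar N)\cap\operatorname{supp}(1-\theta)\big).$$
For configurations $f$ near $\varphi_1$, define $m_\pm(f)$ by
$$E_\chi(m_+)=(1-\theta)E_\chi(f),\qquad E_\chi(m_-)=\theta E_\chi(f).$$
We require $m_+-f$ to have past-compact support and $m_--f$ to have future-compact support. These solutions exist on all of $O$, by Cauchy stability and because the equations are linear outside a compact set. Put $G=F\circ m_-\circ m_+$.

Differentiation gives
$$m_+'=1+\Delta^R_{m_+}\big((1-\theta)P_f-P_{m_+}\big).$$
Each higher derivative is $\Delta^R_{m_+}$ applied to a multidifferential expression in the lower derivatives and the directions. All these sources lie in one past-compact set. By Lemmas 3.1 and 3.2, every derivative of $m_+$ is causal along families. The same holds for $m_-$. So $G$ is admissible. Its support is compact by finite propagation speed.

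Let $h$ vanish near the slab in which $\theta$ varies, and write $h=h_-+h_+$ for its earlier and later parts. Uniqueness gives $m_+'h=h_-$ and $m_-'h_-=0$. So $G$ is supported in that slab.

If $f$ is an arc of $L$, then $\theta E_\chi(f)=0$ on $I^-(N)$ and $(1-\theta)E_\chi(f)=0$ on $I^+(N)$. Uniqueness, order by order, gives $m_-(m_+(f))=m_+(f)=f$ on $N$. ∎

### The quantum statement

An *admissible series* is $F=\sum_{k\ge0}\hbar^kF_k$, with admissible coefficients that have a common domain and a common compact support.

Suppose $L$ is quadratic on $N$, and fix a bisolution two-point kernel on $N$. An admissible series $F$ supported in $N$ then has a Taylor series
$$j_\varphi F=\sum_n\frac1{n!}F^{(n)}[\varphi](\psi,\dots,\psi)\ \in\ \widehat W(N)=\mathcal B(N,L,\varphi).$$

For $\lambda$ as in the Main Theorem, let $\lambda_\varphi$ be the Taylor series of $\lambda(\varphi+\psi)$. Its Bogoliubov series is
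$$\widehat\lambda_\varphi=-i\hbar\,S(v)^{-1}S'(v)\lambda_\varphi\ \in\mathcal B(O,L,\varphi),\qquad v=\chi\ell_\varphi .$$

**Theorem 7.2.** *Let $\varphi_1$ solve $L$ on a region $D$. Suppose that $L$ is quadratic on a Cauchy subregion $N_1$ which is a past set in $D$. For solutions $\varphi$ near $\varphi_1$, let $c_\varphi$ be one of the following:*

* *(i) $j_\varphi F$, where $F$ is supported in a subregion $N_2$ on which $L$ is quadratic;*
* *(ii) $\widehat\lambda_\varphi$.*

*Then there is one admissible series $G$, supported in $N_1$, such that*
$$c_\varphi=j_\varphi G\quad\text{in }\mathcal B(D,L,\varphi)$$
*for all solutions $\varphi$ near $\varphi_1$. On arcs, $G_0$ equals $F_0$ in case (i) and $\int\lambda$ in case (ii). Case (i) also holds when $N_1$ is a future set.*

*Proof.* **Reduction to a compactly supported interaction.** In case (i), choose a compact causally convex $K\subset N_2$ whose interior contains $\operatorname{supp}F$. The set $J^-(K)\setminus(N_1\cup N_2)$ is compact and disjoint from $J^+(K)$. Choose a compactly supported $\chi$ that equals $1$ near this set and vanishes near $J^+(K)$. In case (ii), let $K$ be a compact neighbourhood of $\operatorname{supp}\lambda$, and take $\chi=1$ near $J^-(K)\setminus N_1$.

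The Lagrangians $L_\chi$ and $L$ agree on the Cauchy subregion $D'=N_1\cup I^-(K)$. Solutions of the two theories that agree on $N_1$ agree on $D'$. The identity to be proved is an identity in $\mathcal B(D')$. By Proposition 6.1 and Cauchy stability, we may therefore replace $L$ by $L_\chi$.

Now $L-L_2$ has compact support, disjoint from $N_1$. In case (i) it is also disjoint from $J^+(K)$. We can take $v=\ell_\varphi$ and regard $\mathcal B(D)$ as a subalgebra of $\widehat W_{b_\varphi}(D)$. Write $S=S(\ell_\varphi)$. By (6.1), $\widehat W(N_1)$ is embedded by the ordinary inclusion, and in the two cases
$$c_\varphi=S^{-1}\star j_\varphi F\star S,\qquad c_\varphi=-i\hbar\,S^{-1}\star S'(\ell_\varphi)\lambda_\varphi .\tag{7.1}$$
We compute with these representatives, before passing to the quotient.

**Definition of $G$.** Let $b_0$ be the background of $L_2$. Choose a bisolution $\omega_0$ for it, and a projection $\Pi$ with switch in $N_1$. A different choice of kernel on $N_1$ or $N_2$ only replaces an admissible series by another with the same leading term.

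For any configuration $f$ near $\varphi_1$, let $\Phi(f)$ be the solution that equals $\varphi_1+\Pi(f-\varphi_1)$ on $N_1$. It exists by Cauchy stability. If $f$ is a solution, then $\Phi(f)=f$. With $\varphi=\Phi(f)$, let $r$ be the linear Møller map from $b_0$ to $b_\varphi$. In the description by $\omega_0$, put
$$a(f)=(r^*c_\varphi)\circ\Pi,\qquad G(f)=a(f)\big|_{\psi=0}.$$
In each degree, $a(f)$ is a finite sum. By Section 3 and (T1), its kernels are microcausal along every smooth family $f_z$. They are supported in one compact subset of $N_1$.

**The key identity.** We claim that, for every direction $h$,
$$\partial_ha(f)=\delta_ha(f).\tag{7.2}$$
On the left we differentiate in $f$, and on the right in $\psi$.

Let $u=\partial_h\Phi(f)$. It solves the linearized equation and equals $\Pi h$ on $N_1$, so $u=r\Pi h$. Let $Q=\partial_ub_\varphi$, a quadratic vertex, and put $q=\frac i\hbar T_1(Q)$.

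Let $\nabla$ be the total retarded derivative along $u$. It is $\nabla_Q$ plus the derivative of the explicit dependence on $\varphi$. Put $\mathfrak d=\nabla-\delta_u$. This is a derivation. By transitivity of Møller maps, (7.2) follows from $\mathfrak dc_\varphi=0$.

Since $L(\varphi+\psi)$ depends only on $\varphi+\psi$, we have $\delta_u\ell_\varphi=Q+\partial_u\ell_\varphi$. By (5.1) and (T1),
$$\nabla S=S'(\ell_\varphi)(Q+\partial_u\ell_\varphi)-q\star S=\delta_uS-q\star S .$$
Thus
$$\mathfrak dS=-q\star S,\qquad\mathfrak dS^{-1}=S^{-1}\star q .$$

In case (i), the advanced Møller maps are the identity near $K$. So the total advanced derivative of $j_\varphi F$ is $\partial_uj_\varphi F=\delta_uj_\varphi F$. By (3.4), $\mathfrak d\,j_\varphi F=-[q,j_\varphi F]$. Therefore
$$\mathfrak dc_\varphi=S^{-1}\star\big(q\star j_\varphi F-[q,j_\varphi F]-j_\varphi F\star q\big)\star S=0 .$$

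In case (ii), $\partial_u\lambda_\varphi=\delta_u\lambda_\varphi$. The computation for $S$ therefore also gives
$$\mathfrak d\big(S'(\ell_\varphi)\lambda_\varphi\big)=-q\star S'(\ell_\varphi)\lambda_\varphi .$$
Again $\mathfrak dc_\varphi=0$. This proves (7.2).

**Conclusion.** Both expressions in (7.1) contain only terms of nonnegative degree. So $G$ contains no negative powers of ħ. Since $S-1$ has positive degree, $G_0$ equals $F_0\circ\Phi$ or $(\int\lambda)\circ\Phi$.

Each $G_k$ is smooth along smooth families. On an open subset of a Fréchet space this is equivalent to smoothness [BFR, Appendix]. Iterating (7.2) shows that $a(f)$ is the Taylor series of $G$ at $f$. Hence $G$ is admissible and supported in $N_1$.

For a solution $\varphi$, we obtain $j_\varphi G=r^*c_\varphi$ in $\widehat W_{b_0}(D)$. The isomorphism $r^*$ is the identity on $\widehat W(N_1)$. So $j_\varphi G=c_\varphi$.

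If $N_1$ is a future set, reverse the choices of supports. The element to be represented on $N_1$ is then $S\star j_\varphi F\star S^{-1}$. Use advanced Møller maps, with the derivation $\mathfrak d^A=\mathfrak d+[q,\cdot]$. Now $\mathfrak d^AS=-S\star q$ and $\mathfrak d^Aj_\varphi F=[q,j_\varphi F]$. The same cancellation completes the proof. ∎

## 8. Gluing

### Charts

A *retarded chart* $\mathsf c$ in $O$ consists of a compact set $H\subset O$, a region $N\subset H$, and a Lagrangian $L^{\mathsf c}$ that equals $L$ outside $H$ and is quadratic on $N$. We also fix a bisolution two-point kernel on $N$.

The region $R=I^-(N)\setminus J^+(H)$ is Cauchy in $I^-(N)$. A solution $\varphi\in\mathrm{Sol}(O)$ is in the *domain* of the chart if $\varphi|_R$ extends to a solution $\varphi^{\mathsf c}$ of $L^{\mathsf c}$ on $I^-(N)$. The extension is unique and depends continuously on $\varphi$. Arcs based at $\varphi$ extend uniquely as well.

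Proposition 6.1 gives an injective $*$-homomorphism
$$\iota^{\mathsf c}_\varphi:\ \widehat W(N)\to\mathcal B(I^-(N),L^{\mathsf c},\varphi^{\mathsf c})\cong\mathcal B(R,L,\varphi)\to\mathcal B(O,L,\varphi).$$
*Advanced charts* are defined by reversing time.

Let $\mathscr A_O$ be the sheaf on $\mathrm{Sol}(O)$ of sections $\varphi\mapsto a_\varphi\in\mathcal B(O,L,\varphi)$ that are locally of the form
$$a_\varphi=\iota^{\mathsf c}_\varphi\big(j_{\varphi^{\mathsf c}}F\big),\tag{8.1}$$
for one chart $\mathsf c$ and one admissible series $F$ on $N$.

**Lemma 8.1.** *Near any solution $\varphi_1$, finitely many sections of the form (8.1) can be written in one common chart. The change of chart preserves the function of arcs $\varphi(\varepsilon)\mapsto F_0(\varphi(\varepsilon)^{\mathsf c})$. The sections $\widehat\lambda$ belong to $\mathscr A_O$.*

*Proof.* First suppose that all the charts are retarded. Let $H_0$ be the union of their compact sets. Choose:

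* a Cauchy surface $\Sigma$ strictly in the past of $H_0$;
* a thin relatively compact region $N^*\supset J^-(H_0)\cap\Sigma$;
* a cutoff $\chi$ equal to $1$ on $N^*$, whose support $H^*$ is compact and disjoint from $J^+(H_0)$.

The Lagrangian $L^*=L_{1-\chi}$ of (2.1) defines an advanced chart. By Cauchy stability, its domain contains a neighbourhood of $\varphi_1$. Write $\varphi^*$ for the corresponding solutions.

Take one of the given charts $\mathsf c=(H,N,L^{\mathsf c})$, and put
$$D=I^-(N)\cap I^+(N^*),\qquad D^+=D\setminus J^-(H^*),\qquad D^-=D\setminus J^+(H).$$
The regions $D^\pm$ cover $D$. On $D^+\cap D^-$, both $(L^{\mathsf c},\varphi^{\mathsf c})$ and $(L^*,\varphi^*)$ equal $(L,\varphi)$. Use the first pair on $D^+$ and the second on $D^-$. They glue to a Lagrangian and a solution on $D$.

The region $N^*\cap D$ is a past set in $D$, by causal convexity of $N^*$. It is also Cauchy in $D$. Indeed, points of $D\cap J^-(\Sigma)$ lie in $N^*$ by convexity. From any other point of $D$, a past-directed causal curve reaches $\Sigma$ inside $N^*$ without leaving $D$.

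Theorem 7.2 now gives an admissible series $G$, supported in $N^*\cap D$, with $jF=jG$ in $\mathcal B(D)$. It also gives $F_0=G_0$ on arcs.

The region $D^+\cap D^-$ is Cauchy in $D^+$. This is because a past-directed curve must leave $J^+(H)$ before entering the disjoint closed set $J^-(H^*)$. So $jF$ equals some $c\in\mathcal B(D^+\cap D^-)$ inside $\mathcal B(D^+)$. By injectivity, $c=jG$ inside $\mathcal B(D^-)$. Both chart maps therefore give the image of $c$ in $\mathcal B(O,L,\varphi)$. This is the required change of chart.

The time-reversed argument converts advanced charts into retarded ones, which handles a mixture of the two types.

For $\widehat\lambda$, take a relatively compact region $N\supset\operatorname{supp}\lambda$, with $H=\bar N$ and $L^{\mathsf c}=L$. The same argument applies, using case (ii) of Theorem 7.2. ∎

It follows that $\mathscr A_O$ is a sheaf of $*$-algebras. In a common chart its product is (3.1). It has no ħ-torsion, because ħ is invertible in $\mathcal B$.

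### The classical limit

**Lemma 8.2.** *Sending (8.1) to the function $\varphi(\varepsilon)\mapsto F_0(\varphi(\varepsilon)^{\mathsf c})$ defines an isomorphism of sheaves of $*$-algebras*
$$\sigma:\mathscr A_O/\hbar\mathscr A_O\to\mathscr P_O .$$
*It takes $[a,c]/i\hbar$ to the Peierls bracket.*

*Proof.* **Well defined.** Move two presentations of a section to a common chart. The chart map is injective, so their leading terms have the same Taylor series on linear solutions. They therefore agree on arcs. The resulting function lies in $\mathscr P_O$, by Proposition 7.1 applied to $R\subset I^-(N)$. By (3.1), $\sigma$ is multiplicative.

**Surjective.** Given an admissible functional near $\varphi_1$, construct an advanced chart in the past of its support, as we did for $\widehat\lambda$. Proposition 7.1 replaces the functional by one supported in $N^*\cap D$. This defines a lift.

**Injective.** Suppose $\sigma a=0$, with $a$ given by (8.1). Let $u$ solve the linear equation on $N$. Near $\operatorname{supp}F$, it equals $\Delta h$ for some $h\in C_c^\infty(N)$. On the Cauchy subregion $R$, this solution equals $\Delta h'$ for some $h'\in C_c^\infty(R)$. The latter extends to a linearized solution of $L$ on $O$.

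So any such $u$ is realized, near $\operatorname{supp}F$, by a linearized solution on $O$. Since $P$ is onto, we can construct order by order an arc whose image is $\varphi^{\mathsf c}+\varepsilon u$ near $\operatorname{supp}F$. Hence $F_0^{(n)}[\varphi^{\mathsf c}](u,\dots,u)=0$ for all $n$ and $u$. Thus $jF_0=0$ in $\widehat W(N)$, and $a$ is ħ times the section defined by $(F-F_0)/\hbar$.

**The bracket.** By Lemma 3.1(b), $\langle F',\Delta G'\rangle$ is smooth along families. It therefore has a Taylor series along each arc. We check that this series depends only on the values of $F$ and $G$ on arcs.

Suppose $F$ vanishes on the arcs based at $\varphi$. Let $u(\varepsilon)$ solve the linearized equation along one such arc. Then $\varphi(\varepsilon)+\varepsilon^nu(\varepsilon)$ can be corrected to an arc by terms of order at least $2n$. So $\langle F',u\rangle=O(\varepsilon^n)$ for every $n$. Taking $u=\Delta G'$ gives $\{F,G\}=0$ on these arcs.

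The bracket is also compatible with restriction to subregions. In a chart, it can therefore be computed with representatives in $R$, where it is the bracket of $L$. It can equally be computed with representatives in $N$. There it is the leading term of $[F,G]/i\hbar$, by (3.1). In particular, $\mathscr P_O$ is a sheaf of Poisson algebras. ∎

### Proof of the Main Theorem

Define
$$\mathcal A(O)=\varprojlim_n\ \Gamma\big(\mathrm{Sol}(O),\ \mathscr A_O/\hbar^n\mathscr A_O\big).$$

**Functoriality.** A chart in $O_1$ is also a chart in any larger region $O_2$. Indeed, $J^+(H)\cap I^-(N)\subset O_1$ by causal convexity, so $\varphi^{\mathsf c}$ extends by $\varphi$. The same holds for advanced charts. Restriction of solutions and the maps of Proposition 6.1 therefore pull $\mathscr A_{O_1}$ back into $\mathscr A_{O_2}$. This is functorial and compatible with $\sigma$.

**Part 1.** The sheaf $\mathscr P_O$ has partitions of unity, by the argument of [BFR, §4.2]. Smooth functions of squared local Sobolev seminorms give admissible bump functions with arbitrarily small support in $C^\infty(O)$. The space $\mathrm{Sol}(O)$ is separable and metrizable. Given an open cover, choose countably many subordinate bumps $\beta_i$ such that the interiors of $\{\beta_i=1\}$ cover $\mathrm{Sol}(O)$. Then $\beta_i\prod_{j<i}(1-\beta_j)$ is a locally finite partition of unity. Hence $H^1(\mathrm{Sol}(O),\mathscr P_O)=0$.

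Lemma 8.2 and the absence of torsion give exact sequences
$$0\to\mathscr P_O\xrightarrow{\ \hbar^n\ }\mathscr A_O/\hbar^{n+1}\to\mathscr A_O/\hbar^n\to0 .$$
They remain exact on global sections. So $\sigma:\mathcal A(O)\to\mathcal P(O)$ is onto. Choose a linear right inverse $s$. By induction on $n$, the map $\sum\hbar^kF_k\mapsto\sum\hbar^ks(F_k)$ identifies $\mathcal P(O)[\hbar]/\hbar^n$ with the global sections of $\mathscr A_O/\hbar^n$. Passing to the limit gives $\mathcal P(O)[[\hbar]]\cong\mathcal A(O)$. The commutator formula is Lemma 8.2.

**Part 2.** Local sections coming from spacelike separated regions commute at each solution, by Proposition 6.1(a). They therefore commute in the quotients and in the limit.

**Part 3.** A module map $X[[\hbar]]\to Y[[\hbar]]$ is injective, or surjective, if its reduction modulo ħ is. Under the stated Cauchy hypothesis, restriction is a homeomorphism of solution spaces and a bijection on arcs. Proposition 7.1 then shows that $\mathcal P(O_1)\to\mathcal P(O_2)$ is an isomorphism.

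**Part 4.** Lemma 8.1 and Theorem 7.2 give $\widehat\lambda\in\mathcal A(O)$ with $\sigma\widehat\lambda=\int\lambda$.

For the field equation, take $\lambda=\partial_\tau L(\varphi+\tau f)|_{\tau=0}$. In case (S), integrate the kinetic term by parts. The constant part of $\lambda_\varphi$ integrates to $\langle E(\varphi),f\rangle=0$. Its linear part is $\psi(Pf)$, and the rest is $\delta_f\ell_\varphi$. Since $\Delta^RPf=f$, formula (5.1) gives
$$S'(v)\lambda_\varphi=\tfrac i\hbar\,\psi(Pf)\star S(v)-\delta_fS(v)+\delta_fS(v).$$
This vanishes in $\widehat W$. ∎

### Proof of the Corollary

A compact acausal spacelike hypersurface with boundary extends to a spacelike Cauchy surface of $M$ [BS]. Cut off Cauchy data outside such a piece. Global solvability then shows that a solution on a region agrees, near any given compact set, with a solution on $M$. Applying Borel's lemma to the data, every arc likewise agrees near that set with the Taylor series of a curve of global solutions.

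So an element of $\mathcal P(O)$ is determined by its values on restrictions of global solutions. In particular, all maps $\mathcal P(O_1)\to\mathcal P(O_2)$ are injective. By exhaustion and uniqueness, solutions extend from Cauchy subregions. Parts 2 and 3 of the theorem now give the corollary. ∎
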